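\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amssymb,booktabs,enumerate}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\fX}{\mathfrak X}
\newcommand{\one}{\mathbf 1}
\newcommand{\tv}{\textsc{tv}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Optimal lifting and collision-free walks]{Optimal lifting and collision-free walks\\ for lattices of higher rank}
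\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sarnak's optimal lifting conjecture predicts that almost every element of a congruence quotient of an arithmetic group lifts to an element as small as counting allows. It is known for $\SL_m(\Z)$ and in some other cases, through density theorems for automorphic forms. We prove it for every lattice in a simple group of rank at least two over a local field, and for every family of finite index subgroups. Following Lubetzky, Lubotzky and Parzanchevski, we move along a collision-free flow. We show that for a fundamental direction this flow remains essentially collision-free in every quotient until it fills the space. The proof replaces the Ramanujan property by the Nevo--Zimmer theorem on stationary actions. It also gives cutoff at the optimal time for these flows, from a typical starting point, on all finite quotients of higher rank Bruhat--Tits buildings.
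\end{abstract}

\maketitle

\section{Introduction}

A family of finite quotients of a lattice has \emph{optimal lifting} if almost every element of the quotient comes from a lattice element which is as small as the pigeonhole principle permits. In~\cite{Sar}, Sarnak established this for $\SL_2(\Z)$: almost every element of $\SL_2(\Z/q\Z)$ lifts to a matrix with entries at most $q^{3/2+\epsilon}$. The same is conjectured for other arithmetic groups (see~\cite{GK}). The purpose of this paper is to prove the conjecture for all simple groups of higher rank.

Let $F$ be a local field, Archimedean or not. Let $\bG$ be a simply connected almost $F$-simple group of $F$-rank $d\geq2$, and let $G=\bG(F)$, with a fixed Haar measure. Choose a nontrivial absolutely irreducible representation of $\bG$ defined over $F$, and let $\|g\|$ be the operator norm of $g\in G$ in it. The \emph{growth exponent} $\alpha>0$ is defined by
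\[
\vol\{g\in G:\|g\|\leq T\}=T^{\alpha+o(1)}\qquad(T\to\infty)\,.
\]
A lattice has at most $T^{\alpha+o(1)}$ elements of norm at most $T$, so it cannot move a point to most of an $n$-element set before $T$ reaches about $n^{1/\alpha}$. Our main result is that there is no other obstruction.

\begin{maintheorem}\label{thm:lifting}
Let $\Gamma_0$ be a lattice in $G$, and fix $\epsilon>0$. Let $\Gamma_0$ act transitively on a set $\Omega$ of size $n$. The following hold as $n\to\infty$, uniformly over all such actions.
\begin{enumerate}[(i)]
\item For all but $o(n^2)$ pairs $(\omega,\omega')\in\Omega^2$, there is $\gamma\in\Gamma_0$ with
\[
\omega\gamma=\omega'\qquad\text{and}\qquad\|\gamma\|\leq n^{1/\alpha+\epsilon}\,.
\]
\item Only $o(n^2)$ pairs admit such a $\gamma$ with $\|\gamma\|\leq n^{1/\alpha-\epsilon}$.
\end{enumerate}
\end{maintheorem}

\begin{example}\label{ex:table}
Let $\bG$ be a Chevalley group and $\Omega=\bG(\Z/q\Z)$, so that $n=q^{\dim\bG+o(1)}$. As $q\to\infty$ through all integers, almost every element of $\Omega$ has a lift to $\bG(\Z)$ of norm at most $q^{\theta+\epsilon}$, where $\theta=\dim\bG/\alpha$ is best possible:
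\[
\begin{tabular}{cccc}
\toprule
$\bG$ & representation & $\alpha$ & $\theta$\\
\midrule
$\SL_m$ $(m\geq3)$ & standard & $m(m-1)$ & $1+1/m$\\
$\Sp_{2g}$ $(g\geq2)$ & standard & $g(g+1)$ & $2-1/(g+1)$\\
$G_2$ & $7$-dimensional & $6$ & $7/3$\\
$E_8$ & adjoint & $46$ & $124/23$\\
\bottomrule
\end{tabular}
\]
\end{example}

Golubev and Kamber~\cite{GK} formulated optimal lifting for general lattices. They deduced it from a spectral gap together with the density hypothesis of Sarnak and Xue~\cite{SX}, which limits the number of exceptions to the Ramanujan property and is open in general. The known cases go through this hypothesis, or through the associated counting problem. Kamber and Lavner~\cite{KL} treated the action of $\SL_3(\Z)$ on the projective plane modulo a prime. The first row of the table is due to Assing--Blomer~\cite{AB} and Jana--Kamber~\cite{JK} for squarefree $q$, and to Assing--Blomer--Nelson~\cite{ABN} for all $q$. For definite unitary groups see~\cite{DEP}. To the best of our knowledge, Theorem~\ref{thm:lifting} is new for $\Sp_{2g}(\Z)$ with general $g$, for the exceptional groups, and for general finite index subgroups of $\SL_m(\Z)$. The exceptional pairs cannot be dispensed with, by the work of Kamber and Varj\'u~\cite{KV}.

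Our starting point is an idea of Lubetzky, Lubotzky and Parzanchevski~\cite{LLP}, which extends the use of the nonbacktracking walk in~\cite{LP}. They call a $k$-regular branching operator on a building \emph{collision-free} if no two of its paths with a common start have a common end. They prove that on an $n$-vertex \emph{Ramanujan} quotient such an operator mixes at time $\log_kn$, the earliest time possible. We show that, for flows in certain directions, higher rank can take the place of the Ramanujan assumption.

Fix a maximal split torus $A$, a minimal parabolic subgroup $P\supset A$, and a special maximal compact subgroup $K$ adapted to $A$, so that $G=KP$. Let $Q_1,\ldots,Q_d$ be the maximal proper parabolic subgroups containing $P$. Let $Q=LU$ be one of them, with Levi factor $L\supset A$, and let $U^-$ be the unipotent radical of its opposite. Call $a\in A$ \emph{fundamental} (for $Q$) if it is central in $L$ and $a^tua^{-t}\to e$ as $t\to\infty$ for all $u\in U$. Thus $a$ points along an edge of the Weyl chamber. Conjugation by $a$ multiplies the Haar measure of $U^-$ by a factor $k=k(a)>1$.

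When $F$ is non-Archimedean, let $J\leq K$ be a compact open subgroup with
\begin{equation}\label{eq:iwahori}
J=(J\cap U)(J\cap L)(J\cap U^-)\,,\quad a(J\cap U)a^{-1}\subset J\,,\quad a^{-1}(J\cap U^-)a\subset J\,,
\end{equation}
for instance the Iwahori subgroup, for which $G/J$ is the set of chambers of the building. Then $T_a(gJ)=\{gjaJ:j\in J\}$ is a collision-free $k$-regular branching operator on $G/J$ (see~\S\ref{sec:applications}).

\begin{maintheorem}\label{thm:cutoff}
Suppose that $F$ is non-Archimedean of characteristic other than $2$, and fix a fundamental $a$, a subgroup $J$ as in~\eqref{eq:iwahori}, and $0<\epsilon<1$. Let $\Gamma$ range over any sequence of torsion-free cocompact lattices in $G$ such that $n=|\fX|\to\infty$, where $\fX=\Gamma\backslash G/J$. Let $d_x(t)$ be the total-variation distance from uniform of the random walk of $T_a$ on $\fX$, started at $x$, at time $t$. Then
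\[
\min_{x}d_x\big(\lfloor(1-\epsilon)\log_kn\rfloor\big)\to1\qquad\text{and}\qquad
\frac1n\sum_{x}d_x\big(\lceil(1+\epsilon)\log_kn\rceil\big)\to0\,.
\]
If the $\Gamma$'s are normal subgroups of a fixed lattice, the average may be replaced by a maximum, so the walk has worst-case cutoff at time $\log_kn$.
\end{maintheorem}

Both theorems come from one estimate, valid over every $F$. Call a sequence of lattices $\Gamma<G$ \emph{tame} if their covolumes $N$ tend to infinity, and either they are all contained in one lattice $\Gamma_0$, or $F$ is non-Archimedean and they are torsion-free and cocompact. Let $\sigma_t$ be the uniform distribution on $Ka^tK$, and let $\mu$ be the fixed smoothing measure defined in~\S\ref{sec:information}. We write $\Inf(\cdot\,;\cdot)$ for mutual information.

\begin{maintheorem}\label{thm:information}
Let $a$ be fundamental, and let $\Gamma$ range over a tame sequence. Let $x$ be uniform in $\Gamma\backslash G$, and independently let $g\sim\sigma_t*\mu$, where $t=\lfloor\log_kN\rfloor$. Then
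\[
\Inf(x;xg)=o(\log N)\,.
\]
\end{maintheorem}

We outline the proof. The information starts at about $\log N$. It drops at the full rate $\log k$ as long as the last steps of the flow can be recovered from its two endpoints in the quotient. So consider two paths with the same endpoints, at a time when the flow covers a small part of the space. Choose a random flag at the common start, and carry it along both paths. A limit of this picture is a stationary $G$-space, and the spectral gap prevents it from being measure preserving. By the Nevo--Zimmer theorem, the two resulting flags must share a vertex. On the other hand, a fundamental flow pins down only one vertex of the flag, namely the direction of the path, and leaves the rest of the flag random. Hence a shared vertex forces the two directions to be equal.

The use of stationary limits and the Nevo--Zimmer theorem to study quotients of $G$ follows Fr\k{a}czyk and Gelander~\cite{FG}, who applied it to injectivity radii. The study of cutoff through increments of entropy goes back to Ozawa~\cite{Oz} and Salez~\cite{Sal}. The new ingredient is the comparison of two colliding paths through a random flag.

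\begin{remark}
Some limitations should be noted. We do not prove the density hypothesis, and we say nothing about rank one. The error terms are not effective, whereas~\cite{LLP} obtains a window of order $\log\log n$, for every starting point and every collision-free operator, on Ramanujan complexes.
\end{remark}

When $\Omega$ is a quotient group of $\Gamma_0$, the pair $(\omega,\omega')$ matters only through $\omega^{-1}\omega'$. Theorem~\ref{thm:lifting} therefore gives the conjecture in its usual form.

\begin{maincoro}\label{cor:normal}
Let $\Gamma_0$ be a lattice in $G$ and fix $\epsilon>0$. If $\Gamma\lhd\Gamma_0$ has index $n\to\infty$, then all but $o(n)$ elements of $\Gamma_0/\Gamma$ lift to some $\gamma\in\Gamma_0$ with $\|\gamma\|\leq n^{1/\alpha+\epsilon}$. In particular, this holds for the principal congruence subgroups of all levels.
\end{maincoro}

\section{Information on quotients of finite volume}\label{sec:information}

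Let $o$ be the point fixed by $K$ in the symmetric space or building of $G$. Put $|g|=\operatorname{dist}(o,go)$ and $D_r=\{g:|g|\leq r\}$. Fix $C_0$ so large that $(1+|g|^2)e^{-C_0|g|}$ is integrable, and let $\mu$ be the probability measure with density $\varphi(g)=ce^{-C_0|g|}$. A measure is \emph{radial} if it is a bi-$K$-invariant probability measure with finite first moment. We write $m_K$ for the Haar probability measure of $K$, so that $\sigma_t=m_K*\delta_{a^t}*m_K$, and $m_P,m_Q$ for the $K$-invariant probability measures on $G/P$ and $G/Q$.

For a lattice $\Gamma$ of covolume $N$, let $m$ be the invariant probability measure on $X=\Gamma\backslash G$. Measures on $G$ act on $L^2(X)$ by right convolution, and $L^2_0(X)$ is the space of functions of mean zero. Constants denoted by $C$ never depend on the member $\Gamma$ of a tame sequence, nor on $t$. We use the following standard facts (see~\cite{BHV,Hel,Mac}).
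\begin{enumerate}[(F1)]
\item Radial measures commute under convolution.
\item By property (T), there is $\rho<1$ such that $\mu$ has norm at most $\rho$ on $L^2_0(\Gamma\backslash G)$ for every lattice $\Gamma$.
\item For fundamental $a$, one has $\vol(D_ra^tD_r)\leq e^{C(r+1)}k^t$.
\item There is a fundamental $a$ with $\|a^t\|\leq Ck^{t/\alpha}$ for all $t\geq0$.
\item The cell $U^-\times Q/P$ is open and conull in $G/P$. On it, $m_P$ is equivalent to the product of Haar measure with the $Q$-invariant measure class of $Q/P$. Likewise, $m_Q$ has a continuous density on the conull cell $U^-\subset G/Q$, and $m_K$-almost every element lies in $ULU^-$.
\end{enumerate}
Facts (F3) and (F4) come from the Cartan integration formula. For (F4), let $\chi$ be the highest restricted weight of the representation and $\Sigma$ the sum of the positive roots, with multiplicities. If $g$ has Cartan projection $\lambda$, then $\log\|g\|=\chi(\lambda)+O(1)$. The formula gives $\alpha=\max\Sigma(\lambda)/\chi(\lambda)$ over the closed Weyl chamber, and a ratio of linear forms attains its maximum on an edge. This also gives the values in Example~\ref{ex:table}.

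\begin{definition}
For radial $\nu$, let $p_\nu(x,\cdot)$ be the density with respect to $m$ of $xg$, where $g\sim\nu*\mu$. For $x\sim m$ independent of $g$, put
\[
I(\nu)=\Inf(x;xg)=\E\log p_\nu(x,xg)\,.
\]
We abbreviate $p_t=p_{\sigma_t}$ and $I_t=I(\sigma_t)$.
\end{definition}

\begin{proposition}\label{prop:basic}
Let $\nu,\nu'$ be radial, and let $x\sim m$, $g\sim\nu*\mu$ and $g'\sim\nu'$ be independent. Along a tame sequence the following hold.
\begin{enumerate}[(i)]
\item $|\log p_\nu(yg_1,zg_2)-\log p_\nu(y,z)|\leq C_0(|g_1|+|g_2|)$ for all $y,z\in X$ and $g_1,g_2\in G$.
\item $I(\nu)\leq\log N+C$.
\item $\E\log p_{\nu'}(x,xg)\leq I(\nu)$.
\item $I(\nu)-I(\nu*\nu')=\Inf\big(g';(x,xgg')\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\psi$ is the density of $\nu*\mu=\mu*\nu$, then $p_\nu(\Gamma y,\Gamma z)=N\sum_{\gamma\in\Gamma}\psi(y^{-1}\gamma z)$. Multiplying the argument of $\varphi$, and hence of $\psi$, by $g_1$ on either side changes its value by a factor of at most $e^{C_0|g_1|}$. This gives (i). It also shows that the sum is finite everywhere, since its integral is finite.

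For (ii), data processing and (F1) give $I(\nu)\leq I(m_K)$. By (i),
\[
I(m_K)\leq\log N+\int_X\Psi_\Gamma\,dm+C\,,\qquad\text{where}\quad\Psi_\Gamma(\Gamma y)=\log\sum_{\gamma\in\Gamma}\varphi(y^{-1}\gamma y)\,.
\]
If $F$ is non-Archimedean and $\Gamma$ is torsion-free, the elements $y^{-1}\gamma y$ lie in distinct cosets of $K$, so $\Psi_\Gamma\leq C$. If $\Gamma\leq\Gamma_0$, then $\Psi_\Gamma\leq\Psi_{\Gamma_0}$, and it suffices to see that $\Psi_{\Gamma_0}$ is integrable on $\Gamma_0\backslash G$. Its truncations $f$ to the intervals $[-M,M]$ satisfy $|f(yg_1)-f(y)|\leq2C_0|g_1|$. By (F2), their variances are at most $2C_0^2(1-\rho)^{-1}\int|g_1|^2d\mu$. Their medians are bounded as well, so $\Psi_{\Gamma_0}\in L^2$.

Part (iii) is the nonnegativity of the relative entropy of $p_\nu(x,\cdot)$ with respect to $p_{\nu'}(x,\cdot)$. For (iv), put $y=xgg'$. Since $g'$ is independent of $(x,xg)$, and also of $y$,
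\[
I(\nu)=\Inf\big(x;(y,g')\big)=\Inf(x;y)+\Inf(x;g'\mid y)=I(\nu*\nu')+\Inf\big(g';(x,y)\big)\,.\qedhere
\]
\end{proof}

A sample of $\sigma_t*\mu$ has the form $\kappa a^tg_0$ with $\kappa\sim m_K$ and $g_0\sim\mu$. Since $x\kappa$ is uniform, part (i) gives
\begin{equation}\label{eq:ell}
\big|I_t-\E\log p_t(x,xa^t)\big|\leq C\,.
\end{equation}
Combining this with (i) and (iii), we get
\begin{equation}\label{eq:lipschitz}
I_{t'}\leq I_t+C(|t'-t|+1)\,.
\end{equation}

Once the information is small, a spectral gap completes the mixing.

\begin{proposition}\label{prop:finish}
Let $p(x,\cdot)$ be probability densities on $X$ with $\iint p\,\one_{\{p>M\}}\,dm\,dm\leq\delta$. Let $\tau$ be a probability measure on $G$ which has norm at most $\lambda$ on $L^2_0(X)$. Then
\[
\int_X\|p(x,\cdot)*\tau-m\|_\tv\,dm(x)\leq\delta+\lambda\sqrt M\,.
\]
\end{proposition}

\begin{proof}
Write $p(x,\cdot)=p'+p''$, where $p'$ is the part on which $p\leq M$. Then $\|p'\|_2^2\leq M$, so $\|p'*\tau-\int p'\|_1\leq\lambda\sqrt M$. Also $\|p''*\tau-\int p''\|_1\leq2\int p''$. Add the two bounds, halve, and integrate over $x$.
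\end{proof}

\section{Stationary limits of subcritical walks}\label{sec:stationary}

This section shows that two paths which collide before the space is filled agree in one vertex of a flag. A probability measure $\eta$ on a $G$-space is \emph{stationary} if $\mu*\eta=\eta$. We rely on the following theorem of Nevo and Zimmer~\cite[Theorem~1]{NZ}, which was extended to all local fields by Bader, Boutonnet and Houdayer~\cite[\S5]{BBH}.

\begin{theorem}[\cite{NZ,BBH}]\label{thm:NZ}
Let $G$ be as above, of rank $d\geq2$, and let $\eta$ be an ergodic stationary measure on a compact metrizable $G$-space $Y$. Either $\eta$ is $G$-invariant, or for some $i$ there is an $\eta$-almost everywhere defined, measurable, $G$-equivariant map $Y\to G/Q_i$.
\end{theorem}

We also use the fact that $(G/P,m_P)$ is the Poisson boundary of $\mu$ (see~\cite{Fur,BS}). In particular, for independent $g_j\sim\mu$, the images of the unique stationary measure on $G/Q_i$ under $g_1\cdots g_j$ converge almost surely to a point mass. Applying this to both marginals shows that
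\begin{equation}\label{eq:diagonal}
\text{every stationary measure on $G/Q_i\times G/Q_i$ is carried by the diagonal.}
\end{equation}
For a flag $\beta\in G/P$, we denote its image in $G/Q_i$ by $\beta_i$.

\begin{definition}
Consider a sequence of lattices $\Gamma$, and for each of them a measure $\nu=\nu'*\mu$ with $\nu'$ radial. The sequence is \emph{subcritical} if for every fixed $s$ there are sets $E\subset G$ with $(\mu^{*s}*\nu)(E)\to1$ and $\vol(E)=o(N)$.
\end{definition}

\begin{proposition}\label{prop:vertex}
Along a subcritical sequence, let $z\sim m$ and $u,u'\sim\nu$ be coupled so that each of $u,u'$ is independent of $z$, and $zu=zu'$ almost surely. Let $b\sim m_P$ be independent of $(z,u,u')$. If $(\beta,\beta')$ is a subsequential limit in law of $(u^{-1}b,u'^{-1}b)$, then almost surely $\beta_i=\beta'_i$ for some $i$.
\end{proposition}

\begin{proof}
We first lengthen the paths at their common start. Put
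\[
\bar\mu=\frac1S\sum_{s=1}^S\mu^{*s}\qquad\text{and}\qquad\bar\nu=\bar\mu*\nu\,,
\]
where $S\to\infty$ so slowly that there are still sets $E$ with $\bar\nu(E)\to1$ and $\vol(E)=o(N)$. By (F1),
\begin{equation}\label{eq:almost-stationary}
\|\bar\nu*\mu-\bar\nu\|_\tv\leq1/S\,.
\end{equation}
Take $w\sim\bar\mu$ and $b_0\sim m_P$, independent of each other and of $(z,u,u')$. As $w$ is radial, $w^{-1}b_0$ has law $m_P$, so we may assume that $b=w^{-1}b_0$. Put $x=zw^{-1}$ and $y=zu=zu'$. Then $x,\,wu,\,b_0$ are independent with laws $m,\bar\nu,m_P$, and so are $x,\,wu',\,b_0$.

Next we record what is seen from $y$. Let $\cL$ be the space of functions $h:G\to(0,\infty)$ with $h(e)=1$ and $|\log h(gg')-\log h(g)|\leq C_0|g'|$ for all $g,g'$. It is compact and metrizable under locally uniform convergence, and $G$ acts on it continuously by $(g\cdot h)(g')=h(g^{-1}g')/h(g^{-1})$. Let $p(x,\cdot)$ be the density of $xg$ for $g\sim\bar\nu$, and define
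\[
h_{x,y}(g)=\frac{p(x,yg)}{p(x,y)}\,.
\]
By Proposition~\ref{prop:basic}(i) we have $h_{x,y}\in\cL$, and clearly $h_{x,yg}=g^{-1}\cdot h_{x,y}$.

Pass to a subsequence along which $(h_{x,y},u^{-1}b,u'^{-1}b)$ converges in law to some $(h,\beta,\beta')$. Before the limit, both $(h_{x,y},u^{-1}b)$ and $(h_{x,y},u'^{-1}b)$ have the law of
\[
\big(h_{x,xg},\,g^{-1}b_0\big)\,,\qquad g\sim\bar\nu\,.
\]
So $(h,\beta)$ and $(h,\beta')$ have a common law $\zeta$ on $\cL\times G/P$. Replacing $g$ by $gg'$ applies $g'^{-1}$ to the displayed pair. Since $\mu$ is symmetric, \eqref{eq:almost-stationary} shows that $\zeta$ is stationary. Let $\eta$ be its marginal on $\cL$. We need two properties of $\eta$.

First, for every $g\in G$ and continuous $\psi:\cL\to\mathbb R$,
\begin{equation}\label{eq:RN}
\int\psi(g^{-1}\cdot h)\,h(g)\,d\eta(h)=\int\psi\,d\eta\,.
\end{equation}
Indeed, before the limit the left side is $\iint\psi(h_{x,yg})\,p(x,yg)\,dm(x)\,dm(y)$, and $m$ is invariant under $y\mapsto yg$.

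Second, the constant function $\one\in\cL$ is not an atom:
\begin{equation}\label{eq:no-atom}
\eta(\{\one\})=0\,.
\end{equation}
To see this, consider the unit vectors $f_x=\sqrt{p(x,\cdot)}$ in $L^2(X)$. We have $m(xE)\leq\vol(E)/N$, and $p(x,\cdot)$ gives $xE$ mass at least $\bar\nu(E)$. By Cauchy--Schwarz on $xE$ and on its complement, $\int f_x\,dm\to0$ uniformly in $x$. Hence, for each fixed $s$, (F2) gives
\[
\E\int\sqrt{h_{x,y}(g)}\,d\mu^{*s}(g)=\int_X\langle f_x*\mu^{*s},f_x\rangle\,dm(x)\leq\rho^s+o(1)\,.
\]
The function $h\mapsto\int\sqrt h\,d\mu^{*s}$ is nonnegative and lower semicontinuous, and it equals $1$ at $\one$. Thus $\eta(\{\one\})\leq\rho^s$ for every $s$, proving~\eqref{eq:no-atom}.

Now write $\zeta=\int\delta_h\otimes\theta_h\,d\eta(h)$, and let $\eta=\int\eta_c\,dc$ be the decomposition into ergodic stationary measures, that is, the disintegration over the $G$-invariant sets. Both~\eqref{eq:RN} and the stationarity of $\zeta$ persist after restriction to an invariant subset of $\cL$. Therefore, for almost every $c$, the measure $\eta_c$ satisfies~\eqref{eq:RN} and $\zeta_c=\int\delta_h\otimes\theta_h\,d\eta_c$ is stationary.

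If such an $\eta_c$ is $G$-invariant, then~\eqref{eq:RN} gives $h(g)=1$ almost surely for each $g$, so $\eta_c=\delta_{\one}$. By~\eqref{eq:no-atom}, this happens for a null set of $c$. For the remaining $c$, Theorem~\ref{thm:NZ} provides an index $i$ and an equivariant map $\pi:(\cL,\eta_c)\to G/Q_i$. The image of $\zeta_c$ under $(h,\xi)\mapsto(\pi(h),\xi_i)$ is stationary, so by~\eqref{eq:diagonal} it lies on the diagonal.

It follows that for $\eta$-almost every $h$, there is an $i$ such that the image of $\theta_h$ in $G/Q_i$ is a point mass. Given $h$, both $\beta$ and $\beta'$ have law $\theta_h$, and so $\beta_i=\beta_i'$.
\end{proof}

\section{Collision-free flows in the quotient}\label{sec:flows}

In this section we prove Theorem~\ref{thm:information}. Fix $a$, fundamental for $Q$. Proposition~\ref{prop:generic} upgrades agreement in one vertex to agreement of directions. Proposition~\ref{prop:increment} turns this into a loss of information, and Proposition~\ref{prop:rate} computes its rate.

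\begin{proposition}\label{prop:generic}
Let $g\in G\setminus Q$ and $1\leq i\leq d$. Then $qQ_i\notin gQQ_i/Q_i$ for Haar-almost every $q\in Q$.
\end{proposition}

\begin{proof}
Let $\bQ,\bQ_i$ be the algebraic groups underlying $Q,Q_i$, and let $Z$ be the $\bQ$-orbit of the base point in $\bG/\bQ_i$. It is irreducible, and it is closed because $\bQ\cap\bQ_i$ is parabolic. The relative root system is irreducible, so its lowest root involves every simple root, and occurs neither in $\bQ$ nor in $\bQ_i$. Counting root spaces gives $\dim Z<\dim\bG/\bQ_i$.

As $G$ is Zariski dense in $\bG$, it does not stabilize $Z$. Since $Q$ is a maximal subgroup of $G$ (by the Bruhat decomposition), the stabilizer of $Z$ in $G$ is exactly $Q$. Thus $gZ\neq Z$, and $Z\cap gZ$ is a proper closed subvariety of $Z$. Its preimage in the connected group $\bQ$ is a proper closed subvariety, whose $F$-points form a null set.
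\end{proof}

For $R\geq1$, let $H_R=\KL(a^{-R}m_Q\,\|\,m_Q)$, where $\KL$ denotes relative entropy. If $g\sim\sigma_R$ and $\xi\sim m_Q$ are independent, then $g^{-1}\xi$ has law $m_Q$. By the $K$-invariance of $m_Q$,
\begin{equation}\label{eq:HR}
\Inf(g;g^{-1}\xi)=\E\,\KL(g^{-1}m_Q\,\|\,m_Q)=H_R\,.
\end{equation}

\begin{proposition}\label{prop:increment}
Fix $R\geq1$ and $\epsilon>0$. Along a tame sequence, let $t\to\infty$ with $k^t\leq N^{1-\epsilon}$. Then
\[
\liminf\big(I(\sigma_t)-I(\sigma_t*\sigma_R)\big)\geq H_R\,.
\]
\end{proposition}

\begin{proof}
Pass to a subsequence realizing the lower limit. Let $z\sim m$, $\kappa\sim m_K$, $g_0\sim\mu$ and $g\sim\sigma_R$ be independent, and put
\[
r=g_0g\,,\qquad u=\kappa a^tr\,,\qquad y=zu\,.
\]
Then $u$ has law $\nu=\sigma_t*\mu*\sigma_R$. This sequence is subcritical, by (F3) applied to $E=D_\ell a^tD_\ell$ with $\ell=\sqrt{\log N}$. By Proposition~\ref{prop:basic}(iv), the quantity to be bounded is $\Inf(g;(z,y))$.

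Let $(\kappa',g_0',g')$ be a conditionally independent copy of $(\kappa,g_0,g)$ given $(z,y)$, and define $r'$ and $u'$ from it in the same way. Then $z,u,u'$ are as in Proposition~\ref{prop:vertex}. Take an independent $b\sim m_P$. The laws of $g,r,r'$ are fixed, so along a further subsequence
\[
(g,\,r,\,r',\,u^{-1}b,\,u'^{-1}b)\ \longrightarrow\ (g_*,\,r_*,\,r'_*,\,\beta,\,\beta')\qquad\text{in law.}
\]

We have $ru^{-1}b=a^{-t}\kappa^{-1}b$, where $\kappa^{-1}b$ has law $m_P$ and is independent of $(r,r')$. By (F5), almost surely $\kappa^{-1}b=vqP$ with $v\in U^-$ and $q\in Q$. Since $a$ acts trivially on $Q/P$,
\[
a^{-t}vqP=(a^{-t}va^t)\,qP\ \longrightarrow\ qP\,.
\]
Therefore $r_*\beta$ lies in $Q/P$, it is independent of $(r_*,r'_*)$, and its law belongs to the $Q$-invariant measure class. In the same way, $r'_*\beta'\in Q/P$.

By Proposition~\ref{prop:vertex}, almost surely $\beta_i=\beta'_i$ for some $i$. For this $i$,
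\[
(r_*\beta)_i\in r_*r_*'^{-1}\,QQ_i/Q_i\,.
\]
Condition on $(r_*,r'_*)$. If $r_*r_*'^{-1}\notin Q$, then by Proposition~\ref{prop:generic} the last event has probability zero for each $i$. We conclude that
\[
r_*'^{-1}Q=r_*^{-1}Q\qquad\text{almost surely.}
\]

Consequently, $(g,r'^{-1}Q)$ converges in law to $(g_*,r_*^{-1}Q)$. The latter has the law of $(g,g^{-1}\xi)$, where $\xi=g_0^{-1}Q$ has law $m_Q$ and is independent of $g$. Now $r'$ is conditionally independent of $g$ given $(z,y)$. Data processing, the lower semicontinuity of mutual information under convergence in law, and~\eqref{eq:HR} give
\[
\liminf\Inf\big(g;(z,y)\big)\geq\liminf\Inf(g;r'^{-1}Q)\geq H_R\,.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:rate}
As $R\to\infty$, uniformly in $t\geq0$ and along a tame sequence,
\[
H_R\geq R\log k-o(R)\qquad\text{and}\qquad I_{t+R}\leq I(\sigma_t*\sigma_R)+o(R)\,.
\]
\end{proposition}

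\begin{proof}
Fix $\delta>0$, and choose a compact set $B\subset U^-$ with $m_Q(BQ)\geq1-\delta$. The sets $a^{-R}Ba^R$ stay in a compact subset of $U^-$, and have Haar measure $O_\delta(k^{-R})$. By (F5), the set $a^{-R}BQ$ has $m_Q$-measure $O_\delta(k^{-R})$, whereas its $a^{-R}m_Q$-measure is at least $1-\delta$. Hence $H_R\geq(1-\delta)R\log k-O_\delta(1)$.

For the second bound, let $x\sim m$ and $\kappa\sim m_K$ be independent. Parts (iii) and (i) of Proposition~\ref{prop:basic} give
\[
I(\sigma_t*\sigma_R)\geq\E\log p_{t+R}(x,xa^t\kappa a^R)-C\,.
\]
By (F5), with probability at least $1-\delta$ we have $\kappa=ulv$, with $u,l,v$ in compact subsets of $U,L,U^-$ that depend only on $\delta$. In that case
\[
a^t\kappa a^R=g_1a^{t+R}g_2\,,\qquad g_1=a^tua^{-t}l\,,\quad g_2=a^{-R}va^R\,,
\]
and $|g_1|+|g_2|=O_\delta(1)$. Otherwise the same factorization holds with $g_1=e$ and $g_2=a^{-R}\kappa a^R$, where $|g_2|\leq2R|a|$. Since $xg_1$ is uniform, Proposition~\ref{prop:basic}(i) and~\eqref{eq:ell} yield
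\[
I(\sigma_t*\sigma_R)\geq I_{t+R}-O_\delta(1)-2C_0|a|\delta R\,.
\]
As $\delta$ is arbitrary, both claims follow.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:information}}}]
Fix $0<\epsilon<1$, and put $t_0=\lceil\sqrt{\log N}\rceil$ and $t_1=\lfloor(1-\epsilon)\log_kN\rfloor$. Proposition~\ref{prop:increment} applies to every choice of $t\in[t_0,t_1]$ along the sequence, so it holds uniformly in this range. Together with Proposition~\ref{prop:rate}, it shows that for a large enough fixed $R$ and all large $N$,
\[
I_{t+R}\leq I_t-(1-\epsilon)R\log k\qquad(t_0\leq t\leq t_1)\,.
\]
Iterate this from $I_{t_0}\leq\log N+C$. We reach some $t\in[t_1,t_1+R]$ with $I_t\leq(2\epsilon+o(1))\log N$. By~\eqref{eq:lipschitz}, the information at time $\lfloor\log_kN\rfloor$ is at most $(C\epsilon+o(1))\log N$, where $C$ does not depend on $\epsilon$. Letting $\epsilon\to0$ completes the proof.
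\end{proof}

\section{Optimal lifting and cutoff}\label{sec:applications}

Throughout this section, $t=\lfloor\log_kN\rfloor$, and $x\sim m$ and $g\sim\sigma_t*\mu$ are independent. Since $-p\log p\leq1$ for all $p>0$, Theorem~\ref{thm:information} gives $\E\log_+p_t(x,xg)=o(\log N)$. By Proposition~\ref{prop:basic}(i), the same holds with $a^t$ in place of $g$. Thus, by Markov's inequality, for every fixed $\delta>0$,
\begin{equation}\label{eq:flat}
\P\big(p_t(x,xg)>N^\delta\big)\to0\qquad\text{and}\qquad\P\big(p_t(x,xa^t)>N^\delta\big)\to0\,.
\end{equation}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:lifting}}}]
It suffices to consider an arbitrary sequence of actions with $n\to\infty$. Write $\Omega=\Gamma\backslash\Gamma_0$. The stabilizers $\Gamma$ form a tame sequence, with $N=n\vol(\Gamma_0\backslash G)$. Fix a compact neighborhood $O$ of $e$ which injects into $\Gamma_0\backslash G$. The sets $\gamma O$ for $\gamma\in\Gamma_0$ are disjoint, so $\Gamma_0$ has at most $T^{\alpha+o(1)}$ elements of norm at most $T$. This gives (ii).

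For (i), take $a$ as in (F4). Fix $\delta>0$, and let $s=\lceil\delta\log N/\log(1/\rho)\rceil$. Apply Proposition~\ref{prop:finish} with $p=p_t$, $M=N^\delta$ and $\tau=\mu^{*s}$. By~\eqref{eq:flat} and (F2), the law of $xg'$, for $g'\sim\sigma_t*\mu^{*(s+1)}$, is within $o(1)$ of $m$ in total variation, on average over $x$.

Write $g'=\kappa a^tw$, with $\kappa\in K$ and $w\sim\mu^{*(s+1)}$. By the law of large numbers, $|w|\leq Cs$ with probability $1-o(1)$. Since $\|w\|\leq e^{C(|w|+1)}$, in that case (F4) gives
\[
\|g'\|\leq T:=N^{1/\alpha+C\delta}
\]
for large $N$, with $C$ independent of $\delta$. Call $(x,y)\in X^2$ \emph{reachable} if $y=xg'$ for some $g'$ of norm at most $T$. We have shown that the pairs which are not reachable have $m\otimes m$-measure $o(1)$.

We return to $\Omega$ as in~\cite{GK}. The sets $\omega O\subset X$, for $\omega\in\Omega$, are disjoint, and each has measure $c/n$ for a constant $c>0$. So for all but $o(n^2)$ pairs $(\omega,\omega')$, the set $\omega O\times\omega'O$ contains a reachable pair. That is, $\omega o_1g'=\omega'o_2$ with $o_1,o_2\in O$ and $\|g'\|\leq T$. The element $\gamma=o_1g'o_2^{-1}$ then lies in $\Gamma_0$, takes $\omega$ to $\omega'$, and has norm at most $CT$. For small enough $\delta$ and large $n$, this is at most $n^{1/\alpha+\epsilon}$.
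\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:cutoff}}}]
Let $m_J$ be the Haar probability measure of $J$, and put $\tau=m_J*\delta_a*m_J$. By~\eqref{eq:iwahori} we have $aJa^s\subset Ja^{s+1}J$ for $s\geq0$, so that
\[
\tau^{*s}=m_J*\delta_{a^s}*m_J\,.
\]
The double coset $Ja^sJ$ consists of $[J\cap U:a^s(J\cap U)a^{-s}]=k^s$ cosets of $J$. Hence $T_a$ is $k$-regular and collision-free, and its random walk is right convolution by $\tau$. After $s$ steps the walk is supported on at most $k^s$ points, which gives the first limit.

For the second, note that $n=N/\vol(J)$, and that $\tau^{*t}\leq C\,\sigma_t*\mu$, because $K$ and $J$ are compact and open. So the density $p(x,\cdot)$ of the walk at time $t$ is at most $Cp_t(x,\cdot)$. As $p_t$ is $K$-invariant in each variable, the second part of~\eqref{eq:flat} gives
\[
\iint p\,\one_{\{p>CN^\delta\}}\,dm\,dm\to0\qquad\text{for every fixed }\delta>0\,.
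\]
By Oh's uniform bound on $K$-finite matrix coefficients~\cite{Oh}, there are $C,c>0$, independent of $\Gamma$, such that $\tau^{*s}$ has norm at most $Ce^{-cs}$ on $L^2_0(X)$. Choose $s$ with $t+s=\lceil(1+\epsilon)\log_kn\rceil$, and take $\delta<c\epsilon/\log k$. Proposition~\ref{prop:finish} now gives the second limit.

Finally, suppose that $\Gamma\lhd\Gamma_0$, so that $\Gamma_0$ is cocompact. The group $\Gamma_0/\Gamma$ acts on $\fX$ and commutes with $T_a$, so $d_x$ is constant on its orbits. The stabilizers in $\Gamma_0$ of the points of $G/J$ have bounded order. Hence each orbit contains a proportion of $\fX$ that is bounded away from zero, and the maximum of $d_x$ is at most a constant times its average.
\end{proof}

\begin{remark}
The maximality of $Q$ enters through Proposition~\ref{prop:generic}. For a walk whose drift lies inside the Weyl chamber, Proposition~\ref{prop:vertex} still applies, but it recovers only one vertex of the flag. Thus our argument does not give cutoff for simple random walk on the vertices, which is known for Ramanujan complexes of type $\widetilde A_d$ by~\cite{CP}. For lifting this costs nothing, since by (F4) a fundamental direction already accounts for the growth of the norm ball.
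\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} E.~Assing and V.~Blomer. The density conjecture for principal congruence subgroups. \emph{Duke Math. J.} 173, 2024.

\bibitem{ABN} E.~Assing, V.~Blomer and P.~D. Nelson. Local analysis of the Kuznetsov formula and the density conjecture. Preprint, 2024.

\bibitem{BBH} U.~Bader, R.~Boutonnet and C.~Houdayer. Charmenability of higher rank arithmetic groups. \emph{Ann. H. Lebesgue} 6, 2023.

\bibitem{BS} U.~Bader and Y.~Shalom. Factor and normal subgroup theorems for lattices in products of groups. \emph{Invent. Math.} 163, 2006.

\bibitem{BHV} B.~Bekka, P.~de~la Harpe and A.~Valette. \emph{Kazhdan's Property (T)}. Cambridge University Press, 2008.

\bibitem{CP} M.~Chapman and O.~Parzanchevski. Cutoff on Ramanujan complexes and classical groups. arXiv:1901.09383.

\bibitem{DEP} R.~Dalal, S.~Evra and O.~Parzanchevski. Multi-qubit golden gates. Preprint, 2025.

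\bibitem{FG} M.~Fr\k{a}czyk and T.~Gelander. Infinite volume and infinite injectivity radius. \emph{Ann. of Math.} 197, 2023.

\bibitem{Fur} H.~Furstenberg. A Poisson formula for semi-simple Lie groups. \emph{Ann. of Math.} 77, 1963.

\bibitem{GK} K.~Golubev and A.~Kamber. On Sarnak's density conjecture and its applications. \emph{Forum Math. Sigma} 11, 2023. arXiv:2004.00373.

\bibitem{Hel} S.~Helgason. \emph{Groups and Geometric Analysis}. Academic Press, 1984.

\bibitem{JK} S.~Jana and A.~Kamber. On the local $L^2$-bound of the Eisenstein series. \emph{Forum Math. Sigma} 12, 2024.

\bibitem{KL} A.~Kamber and H.~Lavner. Optimal lifting for the projective action of $\SL_3(\Z)$. \emph{Algebra Number Theory} 17, 2023.

\bibitem{KV} A.~Kamber and P.~P. Varj\'u. Lifting all elements in $\SL_n(\Z/q\Z)$. Preprint, 2023.

\bibitem{LLP} E.~Lubetzky, A.~Lubotzky and O.~Parzanchevski. Random walks on Ramanujan complexes and digraphs. \emph{J. Eur. Math. Soc.} 22, 2020. arXiv:1702.05452.

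\bibitem{LP} E.~Lubetzky and Y.~Peres. Cutoff on all Ramanujan graphs. \emph{Geom. Funct. Anal.} 26, 2016.

\bibitem{Mac} I.~G. Macdonald. \emph{Spherical Functions on a Group of $p$-adic Type}. Ramanujan Institute, Madras, 1971.

\bibitem{NZ} A.~Nevo and R.~J. Zimmer. A structure theorem for actions of semisimple Lie groups. \emph{Ann. of Math.} 156, 2002.

\bibitem{Oh} H.~Oh. Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants. \emph{Duke Math. J.} 113, 2002.

\bibitem{Oz} N.~Ozawa. An entropic proof of cutoff on Ramanujan graphs. arXiv:2009.00837.

\bibitem{Sal} J.~Salez. Cutoff for non-negatively curved Markov chains. \emph{J. Eur. Math. Soc.} 26, 2024.

\bibitem{Sar} P.~Sarnak. Letter to Scott Aaronson and Andy Pollington on the Solovay--Kitaev theorem and golden gates, with an appendix on optimal lifting of integral points. 2015.

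\bibitem{SX} P.~Sarnak and X.~Xue. Bounds for multiplicities of automorphic representations. \emph{Duke Math. J.} 64, 1991.

\end{thebibliography}

\end{document}
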